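# Blow-ups, Zariski openness and moduli of constant scalar curvature Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a polarised manifold of dimension at least two has a constant scalar curvature Kähler (cscK) metric and finite automorphism group if and only if it is bi-asymptotically stable in Donaldson's sense. This holds if and only if its small one-point blow-ups are K-semistable. We prove that having a cscK metric and finite automorphism group is Zariski open in families, and that the cscK locus is constructible with no hypothesis on automorphisms. Finally, cscK manifolds with finite automorphism group and given Hilbert polynomial have a quasi-projective moduli scheme.

## 1. Introduction

A *polarised manifold* $(X,L)$ is a connected smooth complex projective variety with an ample line bundle. It is *cscK* if $c_1(L)$ contains a cscK metric. We write $\mathrm{Aut}(X,L)$ for the group of automorphisms of $X$ preserving $L$, and $\hat X_p$ for the blow-up at $p$, with exceptional divisor $F$.

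Donaldson introduced two stability notions using blow-ups.

* $(X,L)$ is *$\overline K$-stable* [D2] if there is $\gamma_0$ such that $(\hat X_p,\gamma L-F)$ is K-stable for all $p$ and all integers $\gamma\ge\gamma_0$.
* $(X,L)$ is *bi-asymptotically stable* [D3] if $r(\gamma L-F)$ gives a Chow stable embedding of $\hat X_p$ for all $p$, all $\gamma\ge\gamma_0$ and all $r\ge r_0(\gamma)$.

Theorem 1 of [D3] says that a cscK manifold with finite automorphism group is bi-asymptotically stable. Our first result contains the converse.

Call an integer $\kappa\ge1$ *admissible* if $\kappa L$ is very ample and $\kappa L\pm K_X$ are globally generated.

**Theorem A.** *Let $(X,L)$ have dimension $n\ge2$, and let $\kappa$ be admissible. There is $\varepsilon_0>0$, depending only on $n$, $\kappa$ and $L^n$, such that the following are equivalent.*

* (a) *$(X,L)$ is cscK and $\mathrm{Aut}(X,L)$ is finite.*
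* (b) *$(X,L)$ is bi-asymptotically stable.*
* (c) *$(X,L)$ is $\overline K$-stable.*
* (d) *For each $p\in X$ there are arbitrarily small rational $\varepsilon>0$ with $(\hat X_p,L-\varepsilon F)$ K-semistable.*
* (e) *For one rational $\varepsilon\in(0,\varepsilon_0]$, the pair $(\hat X_p,L-\varepsilon F)$ is K-semistable for every $p$.*

A main purpose of a stability criterion is to show that the existence of a canonical metric is an algebraic condition, and then to construct moduli. The next two theorems do this.

**Theorem B.** *Let $(\mathcal X,\mathcal L)\to B$ be a smooth projective family of polarised manifolds over a complex scheme of finite type.*

1. *The set of $b$ for which $(X_b,L_b)$ is cscK with finite automorphism group is Zariski open.*
2. *Suppose a torus $T$ acts on $(\mathcal X,\mathcal L)$ over $B$, and its image in every $\mathrm{Aut}(X_b,L_b)$ is a maximal torus. Then the cscK locus is Zariski open.*
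3. *In general, the cscK locus is constructible.*

**Theorem C.** *The cscK polarised manifolds with finite automorphism group and given Hilbert polynomial form a separated Deligne–Mumford stack of finite type. Its coarse moduli space is a quasi-projective scheme.*

### Previous results

*Existence.* Building on Chen–Cheng [CC] and C. Li [Li], Boucksom–Jonsson [BJ4] and Darvas–Zhang [DZ] characterised cscK manifolds by strengthened forms of K-stability. Trusiani [Tr] then proved that uniform K-stability suffices. J. Liu [Liu] has announced that K-polystability does not suffice.

These criteria involve either a uniform gap or objects more general than test configurations. Theorem A uses only the signs of classical Chow or Donaldson–Futaki weights. Stoppa's argument [St] shows that condition (d) implies K-stability. I know of no earlier proof that it implies existence for general polarisations.

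*Openness.* Openness in the Euclidean topology is classical [FS, LS, RST]. Zariski openness was known in special cases:

* for Kähler–Einstein Fano manifolds with finite automorphism group [D4, O], and more generally for uniformly K-stable $\mathbb Q$-Fano varieties [BL];
* under a priori bounds on the metrics [D4];
* for surfaces polarised in the "controlled cone" [ZZ].

The best general result I know is Dervan's [De]: for finite automorphism groups, the cscK locus is a countable intersection of Zariski open sets.

*Moduli.* Fujiki–Schumacher [FS] constructed the moduli space as a complex analytic space and proved that its compact subspaces are projective. Viehweg [V] proved quasi-projectivity for polarised manifolds with semiample canonical bundle. Separated moduli spaces of polarised manifolds need not be quasi-projective in general [Ko].

### Method

Boucksom and Jonsson [BJ3] express the non-Archimedean Mabuchi functional as an entropy plus the derivative of an energy in the direction $K_X$. We replace this derivative by a difference quotient, an idea related to the $K^\beta$-stability of [DZ]. The terms of the quotient are obtained by counting sections. They can therefore be compared between $X$ and a blow-up, and between the fibres of a family.

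The proofs use the main theorems of the preprints [BJ4] and [Tr], stated in §2.5.

## 2. Background

In this section $L$ may be an ample $\mathbb Q$-line bundle. Put $n=\dim X$, $V=L^n$ and $K=K_X$.

### 2.1 Potentials and measures

The references here are [BHJ, BJ1]. Let $X^{\rm an}$ be the compact Hausdorff space of semivaluations on $X$. It contains the dense set $X^{\rm div}$ of valuations $a\,\mathrm{ord}_G$, where $a\in\mathbb Q_{\ge0}$ and $G$ is a prime divisor over $X$. This set includes the trivial valuation $v_{\rm triv}$. The log discrepancy $A=A_X:X^{\rm an}\to[0,\infty]$ is lower semicontinuous.

Let $\mathcal H=\mathcal H(L)$ be the set of continuous functions
$$\varphi(v)=\max_j\{\lambda_j-v(u_j)/m\},\tag{2.1}$$
where $\lambda_j\in\mathbb Q$ and the $u_j\in H^0(mL)\setminus\{0\}$ are finitely many sections without common zero. We say that such a $\varphi$ has *level $m$*. These functions correspond to normal ample test configurations.

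The Monge–Ampère energy $E$ is increasing and concave on the convex set $\mathcal H$, with $E(0)=0$ and $E(\varphi+c)=E(\varphi)+c$. Put $J(\varphi)=\sup\varphi-E(\varphi)$.

The space $\mathcal E^1\supset\mathcal H$ consists of the decreasing limits of elements of $\mathcal H$ that have finite energy. Strong convergence in $\mathcal E^1$ means pointwise convergence on $X^{\rm div}$ together with convergence of $E$. It implies convergence of $J$.

The energy of a Radon probability measure $\mu$ on $X^{\rm an}$ is
$$\|\mu\|_L=\sup_{\psi\in\mathcal H}\Big\{E(\psi)-\int\psi\,d\mu\Big\}.$$
It is weakly lower semicontinuous. The set $\mathcal M^1$ where it is finite does not depend on $L$.

The Monge–Ampère operator is a bijection $\mathrm{MA}:\mathcal E^1/\mathbb R\to\mathcal M^1$. For $\varphi\in\mathcal H$ the measure $\mathrm{MA}(\varphi)$ is *divisorial*, meaning that it has finite support in $X^{\rm div}$. If $\mu=\mathrm{MA}(\varphi)$, then
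$$\|\mu\|_L=E(\varphi)-\int\varphi\,d\mu,\qquad n^{-1}J(\varphi)\le\|\mu\|_L\le nJ(\varphi),\tag{2.2}$$
and these quantities vanish only for constant $\varphi$. Moreover
$$J_\mu(\psi):=\|\mu\|_L-E(\psi)+\int\psi\,d\mu\ \ge 0$$
is comparable to Aubin's symmetric functional $I(\varphi,\psi)$. The functional $I$ satisfies a quasi-triangle inequality, and $I(\varphi,0)$ is comparable to $J(\varphi)$. The constants in these three statements depend only on $n$.

### 2.2 The Mabuchi functional

By [BJ3, Theorem 2.15], the derivative $\nabla_K\|\mu\|_L=\frac{d}{ds}\big|_{s=0}\|\mu\|_{L+sK}$ exists for $\mu\in\mathcal M^1$. We need the accompanying estimates of [BJ3, §2], obtained by integrating the Hölder bound of Theorem 2.12 there.

If $\kappa$ is admissible, there are $C_0,\alpha>0$ and $s_0\in(0,1/\kappa)$, **depending only on $n$ and $\kappa$**, such that for $\mu\in\mathcal M^1$ and $|s|\le s_0$,
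$$\big|\nabla_K\|\mu\|_L\big|\le C_0\|\mu\|_L,\qquad \Big|\|\mu\|_{L+sK}-\|\mu\|_L-s\nabla_K\|\mu\|_L\Big|\le C_0|s|^{1+\alpha}\|\mu\|_L.\tag{2.3}$$

Set
$$\mathrm{Ent}(\mu)=\int A\,d\mu,\qquad \beta(\mu)=\mathrm{Ent}(\mu)+\nabla_K\|\mu\|_L .$$
Then $M(\varphi)=\beta(\mathrm{MA}(\varphi))$ is the non-Archimedean Mabuchi functional [BJ3]. K-semistability is equivalent to $M\ge0$ on $\mathcal H$ [BHJ].

### 2.3 Filtrations

Let $f:X^{\rm div}\to\mathbb R\cup\{+\infty\}$ be bounded below and not identically $+\infty$. It defines a multiplicative, linearly bounded filtration, in which $u\in H^0(mL)$ has weight
$$\chi_f(u)=\inf_{v\in X^{\rm div}}\{v(u)+mf(v)\}.$$
The *jumping numbers* are the weights of a basis adapted to the filtration. Let $S_L(f)$ be the limit of their mean divided by $m$. Here and below, such limits are over sufficiently divisible $m$.

We have $S_L(\psi)=E(\psi)$ for $\psi\in\mathcal H$, and
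$$S_L(f)=\sup\{E(\psi):\psi\in\mathcal H,\ \psi\le f\text{ on }X^{\rm div}\}.\tag{2.4}$$
Indeed, "$\ge$" follows from monotonicity. For "$\le$", the canonical approximants of $\chi_f$ define elements of $\mathcal H$ below $f$, and their energies tend to $S_L(f)$ [BJ2].

We note two consequences. First, $\|\cdot\|_L$ is the Legendre transform of the concave, increasing, translation-equivariant functional $S_L$ on $C^0(X^{\rm an})$. Convex duality gives
$$S_L(g)=\min_\mu\Big\{\|\mu\|_L+\int g\,d\mu\Big\}\qquad(g\in C^0(X^{\rm an})).\tag{2.5}$$

Second, let $\mu=\sum_{i=1}^r c_i\delta_{v_i}$ be divisorial, with repetitions allowed. For $t\in\mathbb Q^r$, let $S_L(v,t)$ be the above limit for the filtration $\min_i\{v_i(u)+mt_i\}$. By (2.4), $S_L(v,t)=\sup\{E(\psi):\psi(v_i)\le t_i\ \forall i\}$. Hence
$$\|\mu\|_L=\sup_{t\in\mathbb Q^r}\Big\{S_L(v,t)-\sum_ic_it_i\Big\}.\tag{2.6}$$

### 2.4 Torus actions

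The references here are [Li, BJ4]. Let a torus $T$ act on $X$ and $L$, and let $\mathcal H^T$ and $\mathcal E^{1,T}$ be the sets of invariant potentials. An element of $\mathcal H^T$ has the form (2.1) with each $u_j$ an eigensection, of weight $w_j$ say. Its twist $\varphi_\xi$ by a rational cocharacter $\xi$ is obtained by replacing $\lambda_j$ with $\lambda_j+\langle w_j,\xi\rangle/m$.

Twisting extends to $\mathcal E^{1,T}$ and satisfies
$$I(\varphi_\xi,\psi_\xi)=I(\varphi,\psi),\qquad E(\varphi_\xi)=E(\varphi)+\langle\bar w,\xi\rangle,\qquad M(\varphi_\xi)=M(\varphi)+\mathrm{Fut}(\xi).$$
The barycentre $\bar w$ and the Futaki character $\mathrm{Fut}$ are determined by the characters of $H^0(mL)$ for $m\gg0$. They are therefore constant in a connected $T$-equivariant family.

Put $J_T(\varphi)=\inf_\xi J(\varphi_\xi)$. The quasi-triangle inequality gives
$$J_T(\varphi)\le C_n\big(J_T(\psi)+I(\varphi,\psi)\big).\tag{2.7}$$

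### 2.5 Regularisation and existence

We use three results.

**(R)** [Tr, Corollary A]. Every $\varphi\in\mathcal E^1$ is a strong limit of potentials $\varphi_j\in\mathcal H$ with $M(\varphi_j)\to M(\varphi)$. The same holds $T$-equivariantly.

**(Y1)** $(X,L)$ is cscK with finite automorphism group if and only if $M(\varphi)>0$ for every nonconstant $\varphi\in\mathcal E^1$.

This follows from [BJ4, Theorem A]. For the finiteness, a cscK manifold has reductive automorphism group. If that group is infinite, there is a nontrivial product configuration, and it has $M=0$.

**(Y2)** [Tr, Theorem C, together with (R)]. Suppose $T$ induces a maximal torus of $\mathrm{Aut}(X,L)$ and $\mathrm{Fut}=0$ on $T$. Then $(X,L)$ is cscK if and only if $M\ge\sigma J_T$ on $\mathcal H^T$ for some $\sigma>0$. In that case the inequality also holds on $\mathcal E^{1,T}$.

## 3. Blow-ups: proof of Theorem A

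Fix an admissible $\kappa$. Then $\kappa^nV\ge1$, and $L-\varepsilon F$ is ample on every $\hat X_p$ for $0<\varepsilon<1/\kappa$.

Suppose $A(v)<\infty$, and let $p$ be a closed point in the closure of the centre of $v$. The Izumi–Skoda inequality [JM, §5] gives $v(u)\le A(v)\,\mathrm{ord}_p(u)$ for every section $u$. By (2.1) and passage to decreasing limits,
$$\varphi(a\,\mathrm{ord}_p)\le\varphi(v)\qquad\text{for all }\varphi\in\mathcal E^1\text{ and }a\ge A(v).\tag{3.1}$$

**Lemma 3.1.** *For $\varphi\in\mathcal H$ we have $\kappa\varphi+A\ge\kappa\sup\varphi-\kappa^{n+1}VJ(\varphi)$ on $X^{\rm div}$.*

*Proof.* Given $v\in X^{\rm div}$, take $p$ as above. Put $a=A(v)$ and $\tau=\varphi(a\,\mathrm{ord}_p)+a/\kappa$.

Let $\kappa$ divide $m$. A section $u\in H^0(mL)$ with $\mathrm{ord}_p(u)\le m/\kappa$ has $\chi_\varphi(u)\le m\tau$. Since $\kappa L$ is very ample, $mL$ generates $(m/\kappa)$-jets at $p$. So at least $\binom{m/\kappa+n}{n}$ jumping numbers are at most $m\tau$. Asymptotically this is a fraction $1/(\kappa^nV)$ of them.

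All jumping numbers are at most $m\sup\varphi$. Hence $J(\varphi)\ge(\sup\varphi-\tau)/(\kappa^nV)$. Finally, $\kappa\tau\le\kappa\varphi(v)+A(v)$ by (3.1). ∎

The next lemma turns K-semistability into an inequality between filtrations.

**Lemma 3.2.** *Let $Y$ be smooth, and let $D$ be an ample $\mathbb Q$-line bundle with $(Y,D)$ K-semistable. Let $f:Y^{\rm an}\to(-\infty,+\infty]$ be continuous and finite at $v_{\rm triv}$. Then, as $s\downarrow0$ through rational values,*
$$S_{D+sK_Y}(f+sA_Y)\ge S_D(f)-o(s).$$

*Proof.* By (R) and the surjectivity of MA, we have $\beta\ge0$ on $\mathcal M^1$.

Fix a small $s>0$ and write $D_s=D+sK_Y$. The function $f+sA_Y$ is lower semicontinuous. So it is the supremum of the directed set of real continuous functions $g\le f+sA_Y$. For each such $g$, (2.5) gives a measure $\mu_g$ with
$$\|\mu_g\|_{D_s}+\int g\,d\mu_g=S_{D_s}(g)\le S_{D_s}(f+sA_Y).$$

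Let $\mu_s$ be a weak cluster point of the net $(\mu_g)$. For fixed $g_0$, we may replace the integrand by $g_0$ in this inequality once $g\ge g_0$. Pass to the limit using lower semicontinuity of the energy, and then take the supremum over $g_0$. This gives
$$\|\mu_s\|_{D_s}+\int f\,d\mu_s+s\,\mathrm{Ent}(\mu_s)\le S_{D_s}(f+sA_Y)\le f(v_{\rm triv}).$$

Since $f$ is bounded below, $\|\mu_s\|_{D_s}$ is bounded as $s\to0$. By (2.3), so is $\|\mu_s\|_D$. By (2.3) again, the left side is at least
$$\|\mu_s\|_D+\int f\,d\mu_s+s\beta(\mu_s)-O(s^{1+\alpha}).$$

Any $\psi\in\mathcal H(D)$ lying below $f$ on $Y^{\rm div}$ lies below $f$ everywhere, by continuity. So (2.4) gives $\|\mu_s\|_D+\int f\,d\mu_s\ge S_D(f)$. Together with $\beta(\mu_s)\ge0$, this proves the lemma. ∎

Stoppa [St] expands the Futaki invariant of a blow-up in $\varepsilon$, with an error that depends on the test configuration. The following inequality has an error that is uniform over all test configurations.

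**Proposition 3.3.** *Let $n\ge2$, let $0<\varepsilon\le1/(4\kappa)$ be rational, and suppose $(\hat X_p,L-\varepsilon F)$ is K-semistable. Let $\varphi\in\mathcal H$ and $a\in\mathbb Q_{\ge0}$ satisfy*
$$\Delta:=E(\varphi)-\varphi(a\,\mathrm{ord}_p)-a\varepsilon\ge0 .$$
*Then*
$$M(\varphi)\ge V^{-1}\varepsilon^{n-1}\Delta-\kappa^{n+1}\varepsilon^nJ(\varphi).$$

*Proof.* Add a constant to $\varphi$ so that $\varphi(a\,\mathrm{ord}_p)+a\varepsilon=0$. Then $\sup\varphi\ge E(\varphi)=\Delta\ge0$. Put $R=\kappa^{n+1}VJ(\varphi)$. Lemma 3.1 gives
$$\kappa\varphi+A\ge-R\quad\text{on }X^{\rm div}.\tag{3.2}$$

For small rational $s\ge0$ put
$$L_s=L+sK,\qquad\varepsilon_s=\varepsilon-(n-1)s,\qquad V(s)=L_s^n,\qquad S(s)=S_{L_s}(\varphi+sA).$$
Let $\chi_s$ be the filtration on the spaces $H^0(mL_s)$ defined by $\varphi+sA$.

*Step 1: an exact sequence.* On $\hat X=\hat X_p$ put $D=L-\varepsilon F$ and $f(v)=\varphi(v)+\varepsilon v(F)$. Then
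$$D+sK_{\hat X}=L_s-\varepsilon_sF,\qquad A_X(v)=A_{\hat X}(v)+(n-1)v(F).$$
A section $\hat u$ of $m(D+sK_{\hat X})$ is the same as a section $u$ of $mL_s$ vanishing to order at least $m\varepsilon_s$ at $p$. We have $v(u)=v(\hat u)+m\varepsilon_sv(F)$, and hence
$$v(u)+m(\varphi+sA_X)(v)=v(\hat u)+m(f+sA_{\hat X})(v).$$
So $\chi_s$ restricts to the filtration defined by $f+sA_{\hat X}$ on the first term of the sequence
$$0\to H^0\big(\hat X,m(D+sK_{\hat X})\big)\to H^0(X,mL_s)\to mL_s\otimes\mathcal O_X/\mathfrak m_p^{m\varepsilon_s}\to0 .$$
The sequence is exact for large divisible $m$, by Serre vanishing on $\hat X$.

Give the last term the quotient filtration: the weight of a jet is the largest weight of a section lifting it. Let $Q_m(s)$ be the sum of its jumping numbers. Such sums are additive in the exact sequence. Therefore $Q(s)=\lim n!\,m^{-n-1}Q_m(s)$ exists. Writing $\hat S(s)=S_{D+sK_{\hat X}}(f+sA_{\hat X})$, we get
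$$V(s)S(s)=\big(V(s)-\varepsilon_s^n\big)\hat S(s)+Q(s).\tag{3.3}$$

*Step 2: the jet term.* We claim that
$$Q(0)\le0,\qquad Q(s)\ge(1-\kappa s)^{n+1}Q(0)-sR\varepsilon^n.\tag{3.4}$$

If $u\in H^0(mL)$ has $\mathrm{ord}_p(u)<m\varepsilon$, then $\chi_0(u)\le am\varepsilon+m\varphi(a\,\mathrm{ord}_p)=0$. So for $s=0$ every nonzero jet has weight at most $0$. This gives $Q(0)\le0$. It also shows that passing to a further quotient of this jet space can only increase the sum of the jumping numbers.

Choose $g\in H^0(\kappa L+K)$ with $g(p)\ne0$, and put $m'=(1-\kappa s)m$. Multiplication by $g^{ms}$ maps $H^0(m'L)$ to $H^0(mL_s)$. By (3.2),
$$v(ug^{ms})+m(\varphi+sA)(v)\ge v(u)+m'\varphi(v)+ms(\kappa\varphi+A)(v)\ge\chi_0(u)-msR .$$
Thus multiplication by $g^{ms}$ induces an isomorphism of jets modulo $\mathfrak m_p^{m\varepsilon_s}$ that lowers weights by at most $msR$.

Since $\kappa\varepsilon\le n-1$, we have $m\varepsilon_s\le m'\varepsilon$. So the source of this isomorphism is a quotient of $m'L\otimes\mathcal O_X/\mathfrak m_p^{m'\varepsilon}$. It follows that
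$$Q_m(s)\ge Q_{m'}(0)-msR\,\dim\mathcal O_X/\mathfrak m_p^{m\varepsilon}.$$
Letting $m\to\infty$ proves (3.4).

*Step 3: first-order terms.* Let $\mu=\mathrm{MA}(\varphi)$. By (2.4), (2.2) and (2.3),
$$S(s)\le\|\mu\|_{L_s}+\int(\varphi+sA)\,d\mu=\Delta+sM(\varphi)+o(s),$$
while $S(0)=\Delta$. Lemma 3.2 gives $\hat S(s)\ge\hat S(0)-o(s)$.

Put $q=-Q(0)\ge0$ and $V'=nK\cdot L^{n-1}$. Insert these two bounds and (3.4) into (3.3). Subtract the identity at $s=0$, divide by $s$, and let $s\downarrow0$:
$$V'\Delta+VM(\varphi)\ge\big(V'+n(n-1)\varepsilon^{n-1}\big)\hat S(0)+(n+1)\kappa q-R\varepsilon^n.\tag{3.5}$$

By (3.3) at $s=0$,
$$\hat S(0)-\Delta=\frac{\varepsilon^n\Delta+q}{V-\varepsilon^n}\ge0.$$
We have $V'\ge-n\kappa V$, because $\kappa L+K$ is nef. Also $\varepsilon^n/V\le(\kappa\varepsilon)^n\le1/(n+1)$. Hence
$$V'\big(\hat S(0)-\Delta\big)\ge-(n+1)\kappa(\varepsilon^n\Delta+q).$$
When this is substituted into (3.5), the terms in $q$ cancel, and
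$$VM(\varphi)\ge\big(n(n-1)-(n+1)\kappa\varepsilon\big)\varepsilon^{n-1}\Delta-R\varepsilon^n.$$
The bracket is at least $1$, since $n\ge2$ and $\kappa\varepsilon\le1/4$. ∎

**Proof of Theorem A.** With $C_0$ as in (2.3), set
$$\varepsilon_0=\min\Big\{\frac1{2(1+C_0)},\ \frac1{4n\kappa^{n+1}V}\Big\}\le\frac1{4\kappa}.$$

*(a) ⇒ (b), (c).* These implications are known. The first is [D3, Theorem 1]. As explained there, [AP] gives cscK metrics on all the $(\hat X_p,\gamma L-F)$ for large $\gamma$. Their automorphism groups are finite, so [St] gives (c).

*(b) or (c) ⇒ (d), (e).* K-stability implies K-semistability, and so does asymptotic Chow stability [RT].

*(e) ⇒ (a).* Let $\varphi\in\mathcal H$ be nonconstant. Put $\mu=\mathrm{MA}(\varphi)$ and $e=\|\mu\|_L$. We claim that
$$M(\varphi)\ge\frac{\varepsilon^{n-1}}{4V}\,e.\tag{3.6}$$
We may assume $M(\varphi)\le e$. Then $\mathrm{Ent}(\mu)\le(1+C_0)e$, so
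$$\int\big(E(\varphi)-\varphi-\varepsilon A\big)\,d\mu=e-\varepsilon\,\mathrm{Ent}(\mu)\ge e/2 .$$
Choose $v$ in the support of $\mu$ at which the integrand is at least $e/2$. Take $a=A(v)$ and $p$ as in (3.1). Then $\Delta\ge e/2$. Proposition 3.3 and the bound $J(\varphi)\le ne$ give (3.6).

By (2.2) and (R), it follows that $M\ge\varepsilon^{n-1}J/(4nV)$ on $\mathcal E^1$. Now (Y1) gives (a).

*(d) ⇒ (a).* Suppose (a) fails. By (Y1) there is a nonconstant $\varphi\in\mathcal E^1$ with $M(\varphi)\le0$. The measure $\mu=\mathrm{MA}(\varphi)$ has finite entropy, and $\int\varphi\,d\mu<E(\varphi)$. So there is $v$ with $A(v)<\infty$ and $\varphi(v)<E(\varphi)$. By (3.1) there are a point $p$ and a rational $a>0$ with
$$2\delta:=E(\varphi)-\varphi(a\,\mathrm{ord}_p)>0.$$

Suppose $(\hat X_p,L-\varepsilon F)$ is K-semistable, with $\varepsilon\le\min\{\delta/a,1/(4\kappa)\}$. Apply Proposition 3.3 to the approximants $\varphi_j$ from (R), for large $j$, and pass to the limit:
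$$0\ge M(\varphi)\ge V^{-1}\varepsilon^{n-1}\delta-\kappa^{n+1}\varepsilon^nJ(\varphi).$$
This is false for all sufficiently small $\varepsilon$. So (d) fails at $p$. ∎

## 4. Families: proof of Theorem B

The difficulty is that destabilising test configurations on different fibres may have unbounded level. We approximate them at a fixed level, controlling only the energy. We then use a log resolution of the approximation to move the *original* Monge–Ampère measure to a very general fibre. The entropy of the approximation is never needed.

Approximation by multiplier ideals is Demailly's method, used here as in [BBJ]. Blum and Liu [BL] use it uniformly in families in the Fano case. A reader interested only in finite automorphism groups can take $T$ trivial throughout.

### 4.1 Approximation at a fixed level

**Lemma 4.1.** *Let $\kappa$ be admissible for $(X,L)$, let $\ell=(n+1)\kappa+1$, and let $m>\ell$. Let $\varphi\in\mathcal H^T$ and $\mu=\mathrm{MA}(\varphi)$. Then there is $\psi$ of the form (2.1), defined by an eigenbasis of $H^0(mL)$, with*
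$$J_\mu(\psi)\le\frac{\ell\|\mu\|_L+\mathrm{Ent}(\mu)}m.$$

*Proof.* Write $\varphi=\max_j\{\lambda_j-v(u_j)/r\}$ with eigensections $u_j\in H^0(rL)$. Put $k=m-\ell$. Let $\mathfrak a_j$ be the multiplier ideal of $\frac kr\mathrm{div}(u_j)$. These ideals are $T$-invariant and have no common zero.

The bundle $\ell L-K-n\kappa L$ is ample. By Nadel vanishing and Castelnuovo–Mumford regularity, $mL\otimes\mathfrak a_j$ is globally generated [La, §9.4]. For $v\in X^{\rm div}$,
$$\tfrac kr v(u_j)-A(v)\le v(\mathfrak a_j)\le\tfrac kr v(u_j).$$
The first inequality follows from the definition of a multiplier ideal. The second follows from subadditivity [La, §9.5], which gives $\mathcal O(-k\,\mathrm{div}\,u_j)\subset\mathfrak a_j^r$.

Thus $\psi(v)=m^{-1}\max_j\{k\lambda_j-v(\mathfrak a_j)\}$ has level $m$ and is defined by eigensections. These sections and their coefficients define a $T$-invariant weighted flag in $H^0(mL)$, in which we give the whole space the lowest weight. An eigenbasis adapted to this flag defines the same function $\psi$.

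With $c=k/m$ we have $c\varphi\le\psi\le c\varphi+A/m$ on $X^{\rm div}$. Monotonicity and concavity give $E(\psi)\ge cE(\varphi)$. Hence
$$E(\psi)-\int\psi\,d\mu\ge c\|\mu\|_L-\mathrm{Ent}(\mu)/m,$$
which is the assertion. ∎

### 4.2 Moving a measure to another fibre

In §4.2 and §4.3, $B$ is an irreducible variety and $T$ acts on $(\mathcal X,\mathcal L)$ over $B$. Fix $\kappa$ admissible for all fibres. Call a set of closed points of $B$ *thick* if it is not contained in a countable union of proper closed subsets.

**Lemma 4.2.** *Let $G\subset B$ be thick. For each large $m$ there is a nonempty Zariski open set $B_m\subset B$ with the following property.*

*Let $b\in B_m$. Let $\psi$ be defined by an eigenbasis of $H^0(mL_b)$, and let $\mu$ be a divisorial measure on $X_b$. Then there are $b'\in G$, $\psi'\in\mathcal H^T(L_{b'})$ and a $T$-invariant divisorial measure $\mu'$ on $X_{b'}$ such that:*

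1. $\mathrm{Ent}(\mu')\le\mathrm{Ent}(\mu)$;
2. $\|\mu'\|_{L_{b'}+sK_{X_{b'}}}\le\|\mu\|_{L_b+sK_{X_b}}$ *for all rational $s\in[0,1/\kappa)$;*
3. $\int\psi'\,d\mu'=\int\psi\,d\mu$, $\ E(\psi')=E(\psi)$ *and* $J_T(\psi')=J_T(\psi)$.

*Proof.* Take $m$ so large that every $mL_b$ is globally generated and has no higher cohomology. The spaces $H^0(mL_b)$ form a vector bundle, which splits into weight subbundles. Let $P\to B$ be the fibre product of their frame bundles. It is a variety parametrising eigenbases $(u_j)$.

*Step 1: simultaneous resolution.* There are finitely many morphisms $Z\to P$, with $Z$ smooth and irreducible, whose images cover $P$ and over each of which we have:

* a $T$-equivariant projective morphism $\rho:\mathcal Y\to\mathcal X\times_BZ$, birational on each fibre, with $\mathcal Y$ smooth over $Z$;
* a $T$-invariant divisor $\mathcal D=\sum\mathcal D_k$ with simple normal crossings relative to $Z$, containing the exceptional locus and the supports of all $\rho^*\mathrm{div}(u_j)$, and such that each stratum is smooth over $Z$ with nonempty connected fibres.

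Here a stratum is a connected component of an intersection of some of the $\mathcal D_k$. To obtain these data, take an equivariant log resolution over the geometric generic point of an irreducible closed subset of $P$. Spread it out over a generically finite cover, shrink, and apply noetherian induction.

Let $B_m$ be the complement of the closures of the images of those $Z$ that do not dominate $B$. For $b\in B_m$, the basis defining $\psi$ then comes from a point $z_0$ of some $Z$ that dominates $B$. Fix this $Z$. Write $X_z$, $L_z$, $Y_z$ and $u_{j,z}$ for the data over $z\in Z$.

*Step 2: retraction.* A stratum, together with positive rational weights on the components $\mathcal D_k$ containing it, defines a monomial valuation in $X_z^{\rm div}$ for every $z$. It is $T$-invariant because $T$ is connected. Its log discrepancy and its values on the $u_{j,z}$ do not depend on $z$.

Write $\mu=\sum c_i\delta_{v_i}$. Take the smallest stratum containing the centre of $v_i$ on $Y_{z_0}$, with weights $v_i(\mathcal D_{k,z_0})$. Let $v_{i,z}$ be the resulting monomial valuations. If the centre is not contained in $\mathcal D$, take $v_{i,z}=v_{\rm triv}$.

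Then $v_{i,z_0}$ is the usual retraction of $v_i$. By [JM, §§4–5],
$$A(v_{i,z_0})\le A(v_i),\qquad v_{i,z_0}(u)\le v_i(u)\ \text{ for every section $u$ of a line bundle},\tag{4.1}$$
with equality in the second inequality for $u=u_{j,z_0}$.

Put $\mu_z=\sum c_i\delta_{v_{i,z}}$. Define $\psi_z$ by the basis $(u_{j,z})$ and the same coefficients $\lambda_j$ as $\psi$. For every $z$ we have
$$\mathrm{Ent}(\mu_z)\le\mathrm{Ent}(\mu),\qquad\int\psi_z\,d\mu_z=\int\psi\,d\mu.$$

*Step 3: $E(\psi_z)$ and $J_T(\psi_z)$ are constant.* The energy is homogeneous and translation-equivariant in $(\lambda_j)$. So for the first claim we may assume that the $m\lambda_j$ are nonpositive integers.

Consider the ideal $\sum_jt^{-m\lambda_j}\mathcal O(-\rho^*\mathrm{div}\,u_j)$ on $\mathcal Y\times\mathbb A^1_t$. It is cosupported in $\{t=0\}$, so it extends trivially to $\mathcal Y\times\mathbb P^1$. It is monomial for the relative normal crossing divisor $\mathcal D\times\mathbb P^1+\mathcal Y\times\{0\}$. A sequence of blow-ups of strata therefore makes it invertible, equal to $\mathcal O(-\Gamma)$ say, on a space that is smooth and projective over $Z$. By the intersection formula for $E$ [BHJ],
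$$E(\psi_z)=\frac{(L_z-\Gamma_z/m)^{n+1}}{(n+1)V},$$
where $L_z$ is pulled back to the fibre of this space. This number does not depend on $z$.

Consequently
$$J_T(\psi_z)=\inf_\xi\Big\{\max_j\big(\lambda_j+\langle w_j,\xi\rangle/m\big)-E(\psi_z)-\langle\bar w,\xi\rangle\Big\}$$
does not depend on $z$ either.

*Step 4: semicontinuity.* Fix a rational $s\in[0,1/\kappa)$, an integer $q>0$ with $qs\in\mathbb Z$, and rational numbers $a_i$. Consider the function
$$z\mapsto\dim\{u\in H^0(X_z,q(L_z+sK_{X_z})):v_{i,z}(u)\ge a_i\text{ for all }i\}.\tag{4.2}$$
The conditions on $u$ are given by an ideal sheaf on $\mathcal Y$ that is locally generated by monomials in equations of the $\mathcal D_k$. This ideal and its quotient are flat over $Z$, and its formation commutes with restriction to fibres. By the semicontinuity theorem, (4.2) is upper semicontinuous.

There are countably many functions (4.2). So they all take their minimum values outside a countable union of proper closed sets $Z_\nu\subset Z$.

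For very general $b'\in B$, the fibre $Z_{b'}$ is nonempty and each $Z_\nu\cap Z_{b'}$ has smaller dimension than $Z_{b'}$. Since $G$ is thick and $\mathbb C$ is uncountable, there is a point $z'\notin\bigcup Z_\nu$ lying over some $b'\in G$.

Each dimension (4.2) at $z'$ is at most its value at $z_0$. By (4.1), that value is at most the corresponding dimension for the original valuations $v_i$. For large $q$ the full spaces of sections over $b$ and $b'$ have equal dimension. Hence, for every $t$,
$$S_{L_{b'}+sK_{X_{b'}}}\big((v_{i,z'}),t\big)\le S_{L_b+sK_{X_b}}\big((v_i),t\big).$$
Formula (2.6) now gives assertion 2 for $\mu'=\mu_{z'}$. Steps 2 and 3 give assertions 1 and 3, with $\psi'=\psi_{z'}$. ∎

### 4.3 From very general fibres to general fibres

**Proposition 4.3.** *Suppose $T$ induces a maximal torus on every fibre. If the cscK locus in $B$ is thick, then it contains a nonempty Zariski open set.*

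*Proof.* The Futaki character of $T$ vanishes on one fibre, and hence on all. A countable union of sets that are not thick is not thick. So by (Y2) there is $\sigma\in(0,1]$ such that
$$G=\{b: M\ge\sigma J_T\text{ on }\mathcal E^{1,T}(L_b)\}$$
is thick.

Below, $C$ denotes positive constants depending only on $n$ and $\kappa$. Take $\delta\in(0,1)$, a rational $s\in(0,s_0]$ and a large $m$, all to be fixed at the end. Suppose that some $b\in B_m$ is not cscK.

By (Y2) there is $\varphi\in\mathcal H^T(L_b)$ with $M(\varphi)<\delta J_T(\varphi)$. For every $\xi$, (2.2) and (2.3) give $M(\varphi)=M(\varphi_\xi)\ge-CJ(\varphi_\xi)$. Thus $-CJ_T(\varphi)<\delta J_T(\varphi)$, so $J_T(\varphi)>0$. After twisting, we may assume $J(\varphi)\le2J_T(\varphi)$.

Put $\mu=\mathrm{MA}(\varphi)$ and $e=\|\mu\|_{L_b}>0$. Then
$$e\le2nJ_T(\varphi),\qquad\beta(\mu)\le n\delta e,\qquad\mathrm{Ent}(\mu)\le Ce.$$
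Lemma 4.1 gives $\psi$ with $J_\mu(\psi)\le Ce/m$. Lemma 4.2 then gives $b'\in G$, $\psi'$ and $\mu'$. We write $L$ and $K$ for the bundles on either fibre.

By assertion 3 of Lemma 4.2,
$$J_{\mu'}(\psi')+\big(e-\|\mu'\|_L\big)=J_\mu(\psi).$$
The first summand is nonnegative by definition, and the second by assertion 2 at $s=0$. Therefore
$$J_{\mu'}(\psi')\le Ce/m,\qquad e-Ce/m\le\|\mu'\|_L\le e.\tag{4.3}$$

Now apply (2.3) on $X_{b'}$, then Lemma 4.2 and (4.3), and then (2.3) on $X_b$:
$$\begin{aligned}s\beta(\mu')&\le s\,\mathrm{Ent}(\mu')+\|\mu'\|_{L+sK}-\|\mu'\|_L+Cs^{1+\alpha}e\\&\le s\,\mathrm{Ent}(\mu)+\|\mu\|_{L+sK}-\|\mu\|_L+C(s^{1+\alpha}+m^{-1})e\\&\le s\beta(\mu)+C(s^{1+\alpha}+m^{-1})e.\end{aligned}$$

Let $\varphi'$ solve $\mathrm{MA}(\varphi')=\mu'$ with $\sup\varphi'=0$. It is $T$-invariant by uniqueness. Since $b'\in G$,
$$\sigma J_T(\varphi')\le\beta(\mu')\le C\Big(\delta+s^\alpha+\frac1{sm}\Big)e.\tag{4.4}$$

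On the other hand, the bounds on $J_\mu(\psi)$ and $J_{\mu'}(\psi')$ show that $I(\varphi,\psi)$ and $I(\varphi',\psi')$ are at most $Ce/m$. Apply (2.7) on both fibres and use $J_T(\psi)=J_T(\psi')$:
$$e\le2nJ_T(\varphi)\le C\big(J_T(\psi')+e/m\big)\le C\big(J_T(\varphi')+e/m\big).$$
Combining this with (4.4) and dividing by $e$ gives
$$\sigma\le C\Big(\delta+s^\alpha+\frac1{sm}\Big).$$

Choose $\delta$ and $s$ small, and then $m$ large, so that this inequality is false. These choices do not depend on $b$. So every point of $B_m$ is cscK. ∎

### 4.4 Proof of Theorem B

*Part 2.* A subset $U$ of a noetherian space is open if, for each irreducible closed set $B'$ meeting $U$, the set $U\cap B'$ contains a nonempty open subset of $B'$. So we may assume that $B$ is an irreducible variety with a cscK fibre. We must find a nonempty Zariski open set of cscK fibres. After passing to a resolution, we may assume that $B$ is smooth.

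The given cscK metric can be chosen invariant under the compact torus of $T$. Since this torus is maximal, the LeBrun–Simanca deformation theorem applies in its equivariant form [LS, RST]. It gives invariant extremal metrics in $c_1(L_b)$ for all $b$ in a Euclidean neighbourhood. These metrics are cscK, because the Futaki character of $T$ is constant and hence zero.

A nonempty Euclidean open set is thick by Baire's theorem. Proposition 4.3 finishes the proof.

*Part 1.* The groups $\mathrm{Aut}(X_b,L_b)$ are the fibres of a group scheme of finite type, so their dimension is upper semicontinuous. Apply part 2, with $T$ trivial, over the open set where they are finite.

*Part 3.* By noetherian induction it suffices to show the following: an irreducible $B$ has a nonempty open subset over which either every fibre is cscK or none is.

Take a maximal torus in the group of automorphisms of the geometric generic fibre together with lifts to the line bundle. It spreads out to an action of a split torus $T$ over an irreducible variety $Z$ dominating $B$. After shrinking $Z$, the torus is maximal in every fibre. Indeed, maximality means that the identity component of its centraliser is the product of $T$ and a unipotent group, and this decomposition also spreads out.

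By part 2, the cscK locus in $Z$ is either empty or open and dense. Chevalley's theorem gives the required open subset of $B$. ∎

## 5. Moduli: proof of Theorem C

Donaldson's theorem [D1] makes each cscK manifold with finite automorphism group Chow stable for large powers of $L$. It gives no bound on the power that is uniform over the moduli space. We avoid the need for one by a convexity argument in the spirit of Kleiman's projectivity criterion [Kl].

*Step 1: the stack.* Fix the Hilbert polynomial $h$, of degree $n$. By Matsusaka's big theorem, for all large $k$ the bundle $kL$ is very ample without higher cohomology, for every $(X,L)$ with this polynomial.

The moduli stack of these pairs is $[H_k/\mathrm{PGL}_{h(k)}]$. Here $H_k$ is the separated scheme of finite type parametrising $(X,L)$ with a projective basis of $H^0(kL)$; see [V, Chapters 1 and 7]. The natural map from $H_k$ to the Hilbert scheme of $\mathbb P^{h(k)-1}$ is quasi-finite, since a line bundle has finitely many $k$-th roots.

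By Theorem B(1), the cscK pairs with finite automorphism group form an open substack $\mathcal N$. It is Deligne–Mumford and of finite type.

*Step 2: charts containing a given finite set.* Let $\Phi$ be a finite set of closed points of $\mathcal N$. By [D1] and [Z], for large $k$ every member of $\Phi$ is Chow stable in the embedding by $kL$. For large $d$, their $d$-th Hilbert points are then stable [MFK, RT].

In the projective GIT quotient of the Hilbert scheme, choose a hypersurface that contains the complement of the stable locus and misses the image of $\Phi$. Its equation pulls back to a section $t$ on $\mathcal N$ of a positive power of
$$\lambda_{k,d}=(\det\pi_*\mathcal L^{kd})^{h(k)}\otimes(\det\pi_*\mathcal L^{k})^{-d\,h(kd)}.$$
Here $\pi$ is the universal family. This bundle is unchanged when $\mathcal L$ is twisted by a line bundle from the base, so it is defined on $\mathcal N$. The open substack $\mathcal N_t=\{t\ne0\}$ contains $\Phi$.

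The group acts properly on the stable locus [MFK], and hence on its preimage in the separated scheme $H_k$. So $\mathcal N_t$ is separated. Any two closed points of $\mathcal N$ lie in a common $\mathcal N_t$, so $\mathcal N$ is separated.

By the Keel–Mori theorem, $\mathcal N$ has a separated coarse moduli space $N$ of finite type. After taking powers, the bundles $\lambda_{k,d}$ and the sections $t$ descend to $N$. The open subspace $N_t$ is separated and quasi-finite over the affine complement of our hypersurface. By Zariski's main theorem it is a quasi-affine scheme.

Thus $N$ is a scheme, and every finite set of closed points of $N$ lies in some quasi-affine $N_t$.

*Step 3: an ample bundle.* The functorial Knudsen–Mumford expansion [KM, Theorem 4] writes all the bundles $\det\pi_*\mathcal L^j$, for $j$ large, as tensor products of powers of $n+2$ fixed line bundles. This takes place on the $\mathbb G_m$-gerbe over $\mathcal N$ that carries the universal bundle $\mathcal L$. The structure sheaf of the gerbe pushes forward to $\mathcal O_N$, so $\mathrm{Pic}(N)$ injects into the Picard group of the gerbe. Hence the classes $\lambda_{k,d}$ span a subspace $\Lambda\subset\mathrm{Pic}(N)\otimes\mathbb Q$ of finite dimension $r$.

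By Step 2, the open sets $(N_t)^{r+1}$ cover the noetherian scheme $N^{r+1}$. Choose a finite subcover, given by sections $t_1,\dots,t_l$ of bundles with classes $\lambda_1,\dots,\lambda_l\in\Lambda$. For a closed point $x\in N$ put
$$P_x=\mathrm{conv}\{\lambda_i:t_i(x)\ne0\}\subset\Lambda\otimes\mathbb R .$$
These form a finite collection of rational polytopes. Any $r+1$ of them have a common point, by the choice of subcover. By Helly's theorem they all have a common point $\lambda$, which can be taken rational.

For each $x$, write $\lambda=\sum c_i\lambda_i$ as a rational convex combination over the indices with $t_i(x)\ne0$. Only finitely many such expressions are needed. So for one sufficiently divisible $q$, all the products $\prod t_i^{qc_i}$ are sections of a single line bundle $\mathcal A$ of class $q\lambda$.

The nonvanishing locus of the product attached to $x$ contains $x$. It is open in some $N_{t_i}$, so it is quasi-affine. Thus $N$ is covered by quasi-affine nonvanishing loci of sections of $\mathcal A$. Hence $\mathcal A$ is ample, and $N$ is quasi-projective. ∎
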